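# Sharp Strichartz estimates for the wave equation in the Friedlander domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which frequency-localized Strichartz estimates hold for the Dirichlet wave equation in the Friedlander model of a strictly convex domain. The result covers every dimension and all endpoints.

## 1. The result

Let $d\ge2$ and $\Omega=\{(x,y):x>0,\ y\in\mathbb R^{d-1}\}$. Let $\Delta_F=\partial_x^2+(1+x)\Delta_y$, with the Dirichlet condition, act on $L^2(dx\,dy)$. For $2\le q,r\le\infty$ put
$$\sigma=\tfrac{d-1}2,\qquad \delta=\tfrac12-\tfrac1r,\qquad \kappa=\sigma\delta-\tfrac1q,\qquad \beta=d\delta-\tfrac1q .$$
We ask for which $(q,r)$ the estimate
$$\|e^{it\sqrt{-\Delta_F}}f\|_{L^q([0,1];L^r(\Omega))}\le C\lambda^\beta\|f\|_2 \tag{1}$$
holds for all $\lambda\ge1$ and all $f$ whose $\sqrt{-\Delta_F}$-spectrum lies in $[\lambda,2\lambda]$. In Euclidean space it holds for the *admissible* pairs: $\kappa\ge0$ and $(d,q,r)\ne(3,2,\infty)$.

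**Previous results.** Blair, Smith and Sogge [1] proved a restricted range for arbitrary boundaries. The sharp dispersive estimate of Ivanovici, Lebeau and Planchon [6] gives (1) for $\kappa\ge\delta/4$, $q>2$. The best results we know are the following.

- For $d=2$, $\kappa\ge\delta/9$ is sufficient [7] and $\kappa\ge\delta/10$ is necessary [8]. The gap is left open in [8].
- For $d\ge3$, $\kappa>(1-\frac1d)\frac\delta4$ is sufficient, even in general strictly convex domains [9]. Sufficiency of $\kappa\ge\delta/6$ in the model is announced in [7].
- For $d\ge3$ and $r>4$, $\kappa\ge\frac16(\frac14-\frac1r)$ is necessary [4, 8].

The recent papers [10, 15] reach the same exponents as [9, 7] for Neumann and Robin conditions.

**Theorem.** *Let $(q,r)\ne(\infty,2)$.*

*If $d=2$, then (1) holds if and only if $\kappa\ge\delta/10$, that is, $\frac5q+\frac2r\le1$.*

*If $d\ge3$, then (1) holds if and only if one of the following is true:*

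1. *$r>4$ and $\kappa\ge\frac29\left(\frac14-\frac1r\right)$;*
2. *$r\le4$ and $\kappa>0$;*
3. *$d\ge4$, $r<4$ and $\kappa=0$.*

For $d=2$ the sharp $L^q_tL^\infty$ exponent is therefore $5$; the previous upper bound was $36/7$. For $d=3$ it is $9/4$, which was known only to lie between $24/11$ and $12/5$. For $d=5$ the only Euclidean estimate that fails is $(2,4)$. For $d\ge6$ all of them hold. The theorem concerns the model, and we make no claim about general convex domains.

**Method.** Our argument has parallels with Ivanovici's analysis of the quantum bouncing ball [5]. After many bounces she applies Van der Corput bounds to the Airy eigenmode sum. After few bounces she uses the dual sum over reflections and exploits the intermittency of focusing in time. We use this intermittency and a similar division, with Van der Corput's lemma applied in the tangential frequency. Localizing in angle and balancing one-bounce estimates against long-time estimates goes back to [16, 1, 9].

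We add two ingredients. The first is a decomposition by normal velocity and by distance to the caustic, whose pieces gain in $L^2_{t,x,y}$. The second is a counterexample in which transverse dispersion cancels the dispersion created by the reflections.

## 2. Preliminaries

### Airy functions

We use the following facts [7, §2]. Let $-\omega_k$ be the zeros of $\mathrm{Ai}$, with $2<\omega_1<\omega_2<\cdots$. There is a smooth increasing function $L$ with $L(\omega_k)=2\pi k$. For $\omega\gtrsim1$ it satisfies $L'(\omega)\sim\sqrt\omega$ and
$$L(\omega)=\tfrac43\omega^{3/2}+\tfrac\pi2+L_1(\omega),$$
where $L_1$ is a symbol of order $-3/2$. The Airy–Poisson formula is
$$\sum_k\frac{2\pi}{L'(\omega_k)}\phi(\omega_k)=\sum_{N\in\mathbb Z}\int e^{-iNL(\omega)}\phi(\omega)\,d\omega,\qquad\phi\in C_c^\infty. \tag{2}$$
With $\tau(\omega,\eta)=(|\eta|^2+\omega|\eta|^{4/3})^{1/2}$, we have
$$e^{it\sqrt{-\Delta_F}}f=\sum_k\int e^{i(t\tau(\omega_k,\eta)+y\cdot\eta)}\frac{\sqrt{2\pi}\,|\eta|^{1/3}}{\sqrt{L'(\omega_k)}}\mathrm{Ai}(|\eta|^{2/3}x-\omega_k)f_k(\eta)\,d\eta, \tag{3}$$
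where $\sum\|f_k\|_2^2=C\|f\|_2^2$. Functions of $(\omega,\eta)$ thus act as spectral multipliers.

For $z\gtrsim1$ we have $\mathrm{Ai}(-z)=\sum_\pm e^{\pm\frac{2i}3z^{3/2}}a_\pm(z)$, with symbols $a_\pm=c_\pm z^{-1/4}(1+O(z^{-3/2}))$ and $c_\pm\neq0$. On $(0,\infty)$, $\mathrm{Ai}$ is positive and rapidly decreasing. Convolution with $\mathrm{Ai}$ is unitary on $L^2(\mathbb R)$.

Throughout we write
$$H=\lambda^{1/3},\quad T=Ht,\quad X=H^2x,\quad\theta=|\eta|/\lambda,\quad\alpha=\theta^{-2/3}\omega .$$
The Airy factor in (3) is then $\mathrm{Ai}(\theta^{2/3}(X-\alpha))$, and
$$t\tau=\theta\big(H^2T+Tg(\alpha)\big),\qquad g(\alpha)=H^2\big(\sqrt{1+\alpha/H^2}-1\big).$$

### Standard tools

**(T1) Local estimates without boundary** [11, 14, 12]. Let $A$ be a second-order operator on $\mathbb R^d$ with uniformly positive definite leading coefficients, all coefficients being bounded in $C^\infty$. For admissible $(q,r)$ and Littlewood–Paley projections $P_\mu$,
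$$\|P_\mu w\|_{L^q([0,1];L^r)}\lesssim\mu^{\beta-s}\big(\|w(0)\|_{H^s}+\|\partial_tw(0)\|_{H^{s-1}}+\|(\partial_t^2-A)w\|_{L^1H^{s-1}}\big).$$

**(T2) Square functions** [17, 2, 13]. If $G\ge0$ is injective and generates a symmetric sub-Markovian semigroup, then for $1<r<\infty$,
$$\|F\|_r\lesssim\Big\|\Big(\int_0^\infty|sGe^{-sG}F|^2\frac{ds}s\Big)^{1/2}\Big\|_r .$$

**(T3) Raising $r$.** The Dirichlet form of $-\Delta_F$ dominates the Euclidean one. Nash's inequality [3] therefore gives $\|(1-\lambda^{-2}\Delta_F)^{-d}\|_{L^r\to L^{\tilde r}}\lesssim\lambda^{d/r-d/\tilde r}$ for $\tilde r\geq r$. So (1) for $(q,r)$ implies (1) for $(q,\tilde r)$.

**(T4) Van der Corput's lemma.** On an interval where $|\Phi''|\ge E$, we have $|\int e^{i\Phi}a|\lesssim E^{-1/2}(\|a\|_\infty+\|a'\|_1)$.

## 3. Estimates over one bounce

For $c(\omega,\eta)$ supported where $\omega>0$ and $\tau\sim\lambda$, set
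$$\mathcal Ec=\iint e^{i(t\tau+y\cdot\eta)}|\eta|^{1/3}\mathrm{Ai}(|\eta|^{2/3}x-\omega)\,c(\omega,\eta)\,d\omega\,d\eta .$$

**Lemma 1.** *For admissible $(q,r)$, both $\mathcal Ec$ and $\lambda^{-1}\partial_x\mathcal Ec$ have norm $\lesssim\lambda^\beta\|c\|_2$ in $L^q([0,1];L^r(\Omega))$.*

*Proof.* The function $v=\mathcal Ec$ solves $(\partial_t^2-\Delta_F)v=0$ for all real $x$. Moreover $\|\Delta_F^jv(t)\|_{L^2(\mathbb R^d)}\lesssim\lambda^{2j}\|c\|_2$ and $\partial_tv=\Delta_F\mathcal E(c/(i\tau))$. The pair $(\infty,2)$ is immediate, so assume $\beta>0$.

Cover $\overline\Omega$, with bounded overlap, by balls of a fixed small radius in the coordinates $(x,y/\sqrt{1+x_0})$, where $x_0\ge0$ is the height of the centre. In these charts $\Delta_F$ is uniformly elliptic with uniformly smooth coefficients. By interior regularity, the local $H^s\times H^{s-1}$ norms of $(v,\partial_tv)$, weighted by the Jacobians, have $\ell^2$ sum $\lesssim\lambda^s\|c\|_2$ for every $s\ge0$.

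Apply (T1) to a cutoff of $v$ in each chart, with $s=0$ for $\mu\le\lambda$ and with $s$ large for $\mu>\lambda$. The sum over $\mu$ is geometric. The Jacobian contributes $(1+x_0)^{-\sigma\delta}\le1$, and the charts can be summed because $q,r\ge2$. ∎

Fix a small $c_0>0$. Choose real $b,\psi\in C_c^\infty(0,\infty)$ equal to $1$ on $[\frac12,2]$ and on $[1,4]$ respectively. For dyadic $1\le R\le c_0H$ set
$$U_R=b(\theta)\,\psi(\alpha/R^2)\,e^{it\sqrt{-\Delta_F}}.$$
The datum in (1) is an orthogonal sum of pieces $f_R$, on which $\theta\in[\frac12,2]$ and $R^2\le\alpha<4R^2$, and one piece on which $\alpha\ge c_0^2H^2$. For $U_R$, one bounce takes $T$-time comparable to $R$.

**Lemma 2.** *Let $(q,r)$ be admissible.*

*(a) Estimate (1) holds for data with $\alpha\ge c_0^2H^2$.*

*(b) On $\{0\le t\le R/H,\ 0<X\le CR^2\}$, the $L^qL^r$ norm of $U_Rf$ is $\lesssim\lambda^\beta\|f\|_2$.*

*Proof.* The intervals $J_k=[\omega_k,\omega_k+\omega_k^{-1/2}]$ have bounded overlap. With $p_k(\omega)=1-\sqrt{\omega_k}(\omega-\omega_k)$,
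$$F(\omega_k)=\int_{J_k}\big(\sqrt{\omega_k}\,F-p_kF'\big)\,d\omega .$$
Apply this in (3) to $F=e^{it\tau}\mathrm{Ai}(|\eta|^{2/3}x-\omega)$, for which $F'=(it\partial_\omega\tau-|\eta|^{-2/3}\partial_x)F$. The solution becomes
$$\mathcal Ec_1+t\,\mathcal Ec_2+\partial_x\mathcal Ec_3 .$$
For $\|f\|_2=1$, with suprema taken over the supports,
$$\|c_1\|_2\lesssim1,\qquad\|c_2\|_2\lesssim H\sup\omega^{-1/2},\qquad\|c_3\|_2\lesssim\sup(\tau^2-|\eta|^2)^{-1/2}.$$

In case (a), $\tau^2-|\eta|^2\gtrsim\lambda^2$ and hence $\omega\gtrsim H^2$, so Lemma 1 applies.

In case (b), $t\|c_2\|_2\lesssim1$ and $\|c_3\|_2\lesssim1/\xi$, where $\xi=H^2R$. Put $v=\mathcal Ec_3$. Then
$$\partial_x^2v=x\,\mathcal E(|\eta|^2c_3)-\mathcal E(\omega|\eta|^{4/3}c_3),$$
and $x|\eta|^2+\omega|\eta|^{4/3}\lesssim\xi^2$ in our region. The $x$-interval has length $\gtrsim1/\xi$, so $\|\partial_xv\|_r\lesssim\xi\|v\|_r+\xi^{-1}\|\partial_x^2v\|_r$ there. Lemma 1 again applies. ∎

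**Normalization.** From now on time carries the measure $dT$ and space carries the measure $H^{2d+1}dx\,dy$. Estimate (1) becomes
$$\|u\|_{L^q([0,H];L^r)}\lesssim H^{2\kappa}\|u(0)\|_2 . \tag{4}$$

For $r<\infty$ it suffices to prove that $\|U_R\|_{L^2\to L^q([0,H];L^r)}\lesssim H^{2\kappa}$, uniformly in $R$. Indeed, apply (T2) to the Dirichlet operator $G=-\partial_x^2-x\Delta_y$, which is the multiplier $H^4\theta^2\alpha$. By Minkowski's inequality and Schur's test,
$$\Big\|\sum_RU_Rf_R\Big\|_{L^qL^r}^2\lesssim H^{4\kappa}\int_0^\infty\Big(\sum_R\min\big(sR^2,\tfrac1{sR^2}\big)\|f_R\|_2\Big)^2\frac{ds}s\lesssim H^{4\kappa}\|f\|_2^2 .$$

### Decomposition by normal velocity

Put $z=\alpha-X$. Take a partition of unity on $\mathbb R$ consisting of:

- $\varphi_S(z)=\varphi(z/S^2)$ for dyadic $S\ge2$, with $\varphi\in C_c^\infty(0,\infty)$;
- one function $\varphi_1\in C_c^\infty(\mathbb R)$;
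- $\varphi_0(z+j)$ for integers $j\ge0$, with $\varphi_0\in C_c^\infty(-\infty,0)$.

Define $U_{R,S}$ by multiplying the Airy factor in $U_R$ by $\varphi_S(\alpha-X)$. Only $S\lesssim R$ occurs, and these pieces live in $X\lesssim R^2$.

We allow $\varphi_1$ to depend smoothly on $\theta$. The $j$th piece of the third kind is then the $X$-translate of a piece with $S=1$ and cutoff
$$\varphi_0(z)\,\mathrm{Ai}(\theta^{2/3}(j-z))\big/\mathrm{Ai}(-\theta^{2/3}z).$$
This cutoff decays rapidly in $j$ in $C^\infty$. Our bounds for $S=1$ therefore cover these pieces, and we omit them from the notation.

**Lemma 3.** *For admissible $(q,r)$ and any $T$-interval $I$ with $|I|\lesssim R$,*
$$\|U_{R,S}f\|_{L^q(I;L^r)}\lesssim H^{2\kappa}(S/H)^{\kappa/\sigma}\|f\|_2,\qquad\|U_Rf\|_{L^q(I;L^r)}\lesssim H^{2\kappa}\|f\|_2 .$$

*Proof.* Divide the $X$-range into intervals $J$ of length $S^2$ with centres $X_J$. On $J$ we may replace $f$ by its projection $f_J$ to $|\alpha-X_J|\lesssim S^2$. These satisfy $\sum_J\|f_J\|_2^2\lesssim\|f\|_2^2$.

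By Fourier inversion, $\varphi_S(\alpha-X)$ is an absolutely convergent superposition of the functions $e^{is\alpha/S^2}e^{-isX/S^2}$. The first factor is a unitary spectral multiplier and the second has modulus one. So it suffices to estimate $v=U_R\tilde f$ on $J$, where $\tilde f$ has the same localization as $f_J$ and no larger norm.

Airy's equation gives $\partial_X^2v=(X-X_J)v_1+S^2v_2$, where $v_1,v_2$ are of the same kind as $v$. Define $r_0$ by $1/r_0=1/r+\kappa/\sigma$, so that $(q,r_0)$ has $\kappa=0$. By Lemma 2(b), both $v$ and $S^{-2}\partial_X^2v$ are $O(\|f_J\|_2)$ in $L^qL^{r_0}$ over $I\times J$.

Sobolev's inequality in $X$ and Bernstein's inequality in $y$ raise $r_0$ to $r$ at the cost
$$(SH^{d-2})^{\kappa/\sigma}=H^{2\kappa}(S/H)^{\kappa/\sigma}.$$
Summing over $J$ proves the first bound. The second follows from Lemma 2(b), because only pieces of the third kind meet $X>CR^2$. ∎

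### Decomposition in time

Let $K(T,X,X',y)$ be the kernel of $U_{R,S}U_{R,S'}^*$, where $T$ and $y$ now denote differences. Write $\|K\|_{q,r}$ for its norm from $L^{q'}L^{r'}$ to $L^qL^r$.

Fix a large constant $M_0$. A smooth dyadic partition in $T$ gives
$$K=K_0+\sum_{M\ge M_0}K_M .$$
Here $K_0$ is supported in $|T|\lesssim M_0R$, and $K_M=\chi(T/D)K$ is supported in $D/2\le|T|\le2D$, where
$$D=RM\lesssim H .$$

A smooth time cutoff is an average of modulations, so it costs only a constant in these norms. Cut time into intervals of length $R$ and use Lemma 3 and Young's inequality for sequences. For $S=S'$ and admissible $(q,r)$ this gives
$$\|K_0\|_{q,r}\lesssim H^{4\kappa}(S/H)^{2\kappa/\sigma},\qquad\|K_M\|_{q,r}\lesssim M^{2/q}H^{4\kappa}. \tag{5}$$

## 4. Estimates over many bounces

Put
$$\rho=R/\sqrt{SS'}\gtrsim1,\qquad w=\min\big(1,(M+\rho)/\rho^2\big).$$

**Proposition 4.** *There is a decomposition $K_M=\sum_\varepsilon K^\varepsilon$, over dyadic $\varepsilon$ with $\frac1{2\max(S,S')}\le\varepsilon\le1$, such that*
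$$\|K^\varepsilon\|_{\infty,\infty}\lesssim D^{-\sigma}\rho\,\varepsilon^{-1/2},\qquad\|K^\varepsilon\|_{2,2}\lesssim D\rho^{-1}\varepsilon^{1/2}. \tag{6}$$
*If $S=S'$, then terms with $\varepsilon<1$ occur only when $M\lesssim\rho$, and also*
$$\|K^\varepsilon\|_{2,2}\lesssim D\rho^{-1}\varepsilon,\qquad\|K^\varepsilon\|_{2,\infty}\lesssim w\,D^{1-\sigma}\rho\,\varepsilon^{-1/2}. \tag{7}$$

*Proof.* By taking adjoints, it suffices to treat $T>0$. Integrating over the direction of $\eta$ gives
$$K=H^{d-2}\sum_\pm\int e^{i\theta Y_\pm}j_\pm(\lambda|y|\theta)\,b_1(\theta)\,W(\theta)\,d\theta,\qquad Y_\pm=H^2T\pm\lambda|y|. \tag{8}$$
Here $j_\pm$ are symbols of order $-(d-2)/2$ and $b_1\in C_c^\infty(0,\infty)$. With $\alpha_k=\theta^{-2/3}\omega_k$, formula (2) gives two expressions for $W$:
$$W=\sum_k\frac{2\pi}{L'(\omega_k)}e^{i\theta Tg(\alpha_k)}A(\theta,\alpha_k)=\theta^{2/3}\sum_N\int e^{i\theta Tg(\alpha)-iNL(\theta^{2/3}\alpha)}A(\theta,\alpha)\,d\alpha. \tag{9}$$
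The function $A$ is a sum of at most four terms
$$\frac{\psi(\alpha/R^2)^2}{\sqrt{SS'}}\;e^{\frac{2i}3\theta\left(\iota(\alpha-X)^{3/2}+\iota'(\alpha-X')^{3/2}\right)}\;a\Big(\theta,\frac{\alpha-X}{S^2}\Big)\,\tilde a\Big(\theta,\frac{\alpha-X'}{S'^2}\Big),$$
with $a,\tilde a$ bounded in $C_c^\infty$. If $S=1$ then $\iota=0$. If $S\ge2$ then $\iota=\pm1$ and $\alpha-X\sim S^2$. The same holds for $\iota'$. Terms with a zero sign are omitted below.

If $|y|\ge t/2$, then $H^{d-2}j_\pm$ and its $\theta$-derivatives are $O(D^{1/2-\sigma})$.

**Step 1: the eigenmode sum.** We draw three conclusions from the first expression in (9).

(a) *We have $\|K_M\|_{2,2}\lesssim D/\rho$.* Take the Fourier transform in $(T,y)$. The multiplier is an operator on $L^2(dX)$ with kernel
$$\sum_kO(R^{-1})\,D\,\hat\chi\big(D(\varpi-\theta g(\alpha_k))\big)\,A(\theta,\alpha_k),$$
where $\varpi$ is the shifted time frequency. The numbers $g(\alpha_k)$ are $\gtrsim1/R$ apart, and $A$ has Hilbert–Schmidt norm $\lesssim\sqrt{SS'}$. This proves (a).

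(b) *If $|y|<t/2$, then $K_M=O(H^{-\infty})$.* Here $|Y_\pm|\gtrsim H^2D$, while the rest of the phase has $\theta$-derivative $O(DR^2)$, which is much smaller. In the variable $R^2\theta$, the amplitude has bounded derivatives. The phase has first derivative $\gtrsim H^2D/R^2\ge H$ and higher derivatives $O(D)$. Integration by parts proves (b).

(c) *The proposition holds if $M>R^2$.* At fixed $\omega$,
$$\partial_\theta^2\big(\theta g(\alpha)\big)=-\frac{2\alpha}{9\theta}\,(g'-2\alpha g''),$$
which has size $R^2$ because $g'\sim1$ and $g''<0$. The Airy phases have second derivative $O(R^4)$, whereas $DR^2\ge\sqrt{M_0}\,R^4$. The amplitudes have bounded variation in $\theta$. Applying (T4) to each of the $O(R^3)$ modes gives, for $|y|\geq t/2$,
$$|K_M|\lesssim D^{1/2-\sigma}\,R^3\,R^{-1}(SS')^{-1/2}(DR^2)^{-1/2}=D^{-\sigma}\rho .$$
Since $w\sim1$ when $S=S'$, we may take $K^1=K_M$.

From now on $M\le R^2$, and we use the second expression in (9).

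**Step 2: the caustic.** Choose a large $C$ independent of $M_0$. If $N\notin[M/C,CM]$, the $\alpha$-derivative of the phase has size $D+|N|R$, and its higher derivatives are $O(D+|N|R)$. These terms contribute $O(D^{-\infty})$ to $W$. We place them in $K^1$.

For the remaining $N$, the factor $e^{-iNL_1}$ is a symbol of order zero in $\alpha\sim R^2$, and we absorb it into the amplitude. The phase is $\theta\Phi_N$, where
$$\Phi_N=Tg(\alpha)-\tfrac43N\alpha^{3/2}+\tfrac23\iota(\alpha-X)^{3/2}+\tfrac23\iota'(\alpha-X')^{3/2}.$$
Set $h=1/g'=2\sqrt{1+\alpha/H^2}$ and $P=2h\sqrt\alpha$. Then
$$\Phi_N'=g'\cdot(T-T_N),\qquad T_N=NP-h\big(\iota\sqrt{\alpha-X}+\iota'\sqrt{\alpha-X'}\big).$$
The travel time $T_N$ does not depend on $T$, $y$ or $\theta$. Its derivative is
$$T_N'=NP'-hv+O(R/H^2),\qquad NP'\sim M/R,$$
where $v=(p_1+p_2)/2$, $p_1=\iota(\alpha-X)^{-1/2}$ and $p_2=\iota'(\alpha-X')^{-1/2}$.

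If $S=S'=1$, then $T_N'\sim M/R$ and we make no further decomposition. Otherwise let $S_*$ be the smallest of those among $S,S'$ that are at least $2$. We claim that wherever $|T_N'|\le c_1M/R$, with $c_1$ small,
$$S_*\lesssim\frac RM,\qquad|T_N''|\sim\frac M{RS_*^2},\qquad|\partial_\alpha^jT_N'|\lesssim\frac MR\,S_*^{-2j}. \tag{10}$$
Indeed, there $|v|\sim M/R$, while always $|v|\lesssim1/S_*$. This gives the first bound. The derivative $v^{(j)}$ is a multiple of $p_1^{2j+1}+p_2^{2j+1}$. Factoring out $p_1+p_2$ gives $|v^{(j)}|\lesssim|v|S_*^{-2j}$. Since $p_1^2-p_1p_2+p_2^2\sim S_*^{-2}$, it also gives $|v'|\sim|v|S_*^{-2}$. The terms of $T_N''$ other than $-hv'$ are $O(M/R^3)$, which is negligible because $S_*\lesssim R/M_0$. The higher derivative bounds follow from Leibniz's rule. This proves (10).

Put $\varepsilon_0=1/(2S_*)$. Take a dyadic partition of unity $(\chi_\varepsilon)_{\varepsilon_0\le\varepsilon\le1}$ on $\mathbb R$ such that:

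- $\chi_1$ vanishes near $0$ and equals $1$ outside $(-c_1,c_1)$;
- $\chi_\varepsilon$ is supported in $|\cdot|\sim\varepsilon$ for $\varepsilon_0<\varepsilon<1$;
- $\chi_{\varepsilon_0}$ is supported in $|\cdot|\lesssim\varepsilon_0$.

Define $K^\varepsilon$ by inserting $\chi_\varepsilon(RT_N'/M)$ in each term. By (10), the $j$th $\alpha$-derivative of this cutoff is $O((\varepsilon S_*^2)^{-j})=O(S_*^{-j})$. Also by (10), when $S=S'$ the terms with $\varepsilon<1$ vanish unless $M\lesssim\rho$.

**Step 3: the $L^2$ bounds.** Let $\varepsilon<1$ and suppose, say, that $S_*=S$. Since
$$\partial_XT_N'=-\frac{\iota h}{4(\alpha-X)^{3/2}}+\frac{\iota h'}{2(\alpha-X)^{1/2}},$$
we have $|\partial_XT_N'|\sim S^{-3}$. For fixed $\alpha$, $N$ and $X'$, the cutoff therefore confines $X$ to a set of measure $\lesssim\varepsilon S^3M/R\lesssim\varepsilon S^2$.

Drop the time cutoff and take the Fourier transform of the $N$th term in $(T,y)$. This fixes $\theta$ and $\alpha$. The remaining kernel in $(X,X')$ has size $O((SS')^{-1/2})$ and support of measure $\lesssim\varepsilon S^2S'^2$. Its Hilbert–Schmidt norm is $\lesssim\sqrt{\varepsilon SS'}$. If $S=S'$, the sections in both variables are small, and Schur's test gives the better bound $\varepsilon S$.

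Summing over the $O(M)$ values of $N$ proves both $L^2$ bounds for $\varepsilon<1$. The bound for $K^1$ follows by subtraction from Step 1(a).

**Step 4: the pointwise bound.** Suppose first that $|y|<t/2$. Then $|Y_\pm+\Phi_N|\gtrsim H^2D$. Integration by parts in $\theta$ gives $K^\varepsilon=O(H^{-\infty})$ for $\varepsilon<1$. The same follows for $K^1$ by Step 1(b).

Now let $|y|\ge t/2$. Up to $O(D^{-\infty})$ and a finite sum over signs,
$$K^\varepsilon=\frac{D^{1/2-\sigma}}{\sqrt{SS'}}\sum_{N\sim M}I_N,\qquad I_N=\iint e^{i\theta(Y+\Phi_N(\alpha))}a_N\,d\alpha\,d\theta,$$
where $|\partial_\alpha^j\partial_\theta^la_N|\lesssim\min(S,S')^{-j}$. We must show that
$$\sum_N|I_N|\lesssim B:=\big(R/(\varepsilon M)\big)^{1/2}.$$

*Each term is $O(B)$.* The function $T_N'$ is algebraic of bounded degree, so it has $O(1)$ intervals of monotonicity. Hence $a_N$ has bounded variation in $\alpha$. In the variable $g(\alpha)$, the second derivative of $\Phi_N$ is $-hT_N'$. Thus (T4) gives $|I_N|\lesssim B$ for every piece except $\varepsilon=\varepsilon_0$. For that piece, (10) shows that the $\alpha$-support has measure $\lesssim S_*\lesssim(S_*R/M)^{1/2}\lesssim B$.

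*Only $O(1)$ terms matter.* Put $n(\alpha)=T/P(\alpha)$ and $F(\alpha)=Y+T(g-\frac23\alpha g')$. Then
$$T-T_N=(n-N)P+O(R),\qquad Y+\Phi_N=F+\tfrac43\alpha^{3/2}(n-N)+O(R^3).$$
We have $F'\sim D$ and $|n'|\lesssim D/R^3$. Let $\alpha_0$ minimize $|F|$ on the interval of integration. Then $|n(\alpha)-n(\alpha_0)|\lesssim|F(\alpha)|/R^3$. Consequently, at every $\alpha$,
$$\Delta_N:=|N-n(\alpha_0)|\lesssim1+\frac{|T-T_N|}R+\frac{|Y+\Phi_N|}{R^3}.$$

When $\Delta_N$ is large, split $I_N$ by a smooth cutoff in $(T-T_N)/(c\Delta_NR)$, with $c$ small. Since $M\le R^2$, all derivatives of $T_N$ and of $\Phi_N'$ of positive order are $O(R)$. In particular the cutoff has bounded derivatives. On one part $|\Phi_N'|\gtrsim\Delta_NR$, and we integrate by parts in $\alpha$. On the other $|Y+\Phi_N|\gtrsim\Delta_NR^3$, and we integrate by parts in $\theta$.

Thus $I_N=O((\Delta_NR)^{-\infty})$ for large $\Delta_N$. Since $B\ge R^{-1/2}$, this completes the proof of (6).

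**Step 5: intermittency in time.** Let $S=S'$. If $w\sim1$, the second bound in (7) follows from (6). Otherwise $S\ll R$, so $X,X'\sim R^2$ on the support.

Put $\ell=S+S^2M/R=wR$. On the support,
$$T_N=NP(X)+O(\ell),\qquad|\partial_\alpha^jT_N|\lesssim\ell S^{-2j}\quad(j\ge1).$$
If $|T-NP(X)|=\Delta\ell$ with $\Delta$ large, two integrations by parts in $\alpha$ give
$$|I_N|\lesssim S^2(\Delta\ell S)^{-2}\lesssim B\Delta^{-2}.$$
Hence $\int\sup_{X',y}\sum_N|I_N|\,dT\lesssim M\ell B=wDB$, and so
$$\sup_X\int\sup_{X',y}|K^\varepsilon|\,dT\lesssim w\,D^{1-\sigma}\rho\,\varepsilon^{-1/2}.$$
The same holds with $X$ and $X'$ interchanged.

Given two functions in $L^2L^1$, write their moduli at each time as a scalar times a probability measure in space. Averaging $|K^\varepsilon|$ against these measures gives a kernel in the two time variables. Schur's test applies to it by the two bounds just proved. This proves (7). ∎

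For $S=S'$ and $2\le q\le r$, interpolate between the $(2,2)$, $(2,\infty)$ and $(\infty,\infty)$ bounds. The weights are $2/r$, $\nu:=2/q-2/r$ and $1-2/q$. We obtain
$$\|K^\varepsilon\|_{q,r}\lesssim D^{-2\kappa}\rho^{4\delta-1}w^\nu\varepsilon^{1-3\delta}. \tag{11}$$
Summing (6) over $\varepsilon$ also gives, for $S=S'$,
$$\|K_M\|_{\infty,\infty}\lesssim D^{-\sigma}RS^{-1/2}. \tag{12}$$

## 5. Sufficiency

### (A) $d\ge4$, $\kappa=0$, $r<4$

Fix $R$. Let $\mathcal K_0$ and $\mathcal K_M$ be the time blocks of the full kernel of $U_RU_R^*$. By Lemma 3, $\|\mathcal K_0\|_{q,r}\lesssim1$. Interpolating the two bounds in (6) gives
$$\|K^\varepsilon\|_{r,r}\lesssim D^{2/r-2\sigma\delta}\big(\varepsilon^{1/2}/\rho\big)^{1-4\delta}.$$
As $\delta<1/4$, this is summable in $\varepsilon$, $S$ and $S'$. Therefore
$$\|\mathcal K_M\|_{r,r}\lesssim D^{2/r-2\sigma\delta}\qquad(2\le r<4). \tag{13}$$

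Suppose first that $2<q<r$; this range is nonempty because $d\ge4$. For a function $F$ on space-time let $F^*=(\mathcal M\|F(\cdot)\|_{r'}^{r'})^{1/r'}$, where $\mathcal M$ is the maximal operator in time. Applying (13) on time intervals of length $D$ gives
$$\sum_M|\langle\mathcal K_MF,G\rangle|\lesssim\sum_DD^{-2/q}\iint_{|T-T'|\lesssim D}F^*(T')G^*(T)\lesssim\iint\frac{F^*(T')G^*(T)}{|T-T'|^{2/q}}.$$
Since $q'>r'$, the Hardy–Littlewood–Sobolev inequality and the maximal theorem bound this by $\|F\|_{L^{q'}L^{r'}}\|G\|_{L^{q'}L^{r'}}$. Interpolation with $(\infty,2)$ then gives all pairs in (A) with $q>2$.

It remains to treat $q=2$, which occurs when $d\ge6$. Write $\delta_a=\frac12-\frac1a$ and consider the bound
$$|\langle\mathcal K_MF,G\rangle|\lesssim D^{1-\sigma(\delta_a+\delta_b)}\|F\|_{L^2L^{a'}}\|G\|_{L^2L^{b'}}.$$
For $2\le a=b<4$ it follows from (13) and Hölder's inequality on intervals of length $D$. For $b=2$ and $2\le a<r$, or the reverse, it follows in the same way from the non-endpoint estimates and conservation of energy.

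Since $r<4$, interpolation gives the bound for all $(1/a,1/b)$ near $(1/r,1/r)$. This is the conclusion of [12, Lemma 4.1]. Keel and Tao's summation argument [12, §§5–6] uses only this bound, and it yields
$$\sum_M|\langle\mathcal K_MF,G\rangle|\lesssim\|F\|_{L^2L^{r'}}\|G\|_{L^2L^{r'}}.$$
This proves (A).

In the remaining cases $\kappa>0$. We use the triangle inequality in $S$, together with the following bound for the kernels with $S'=S$:
$$\|U_{R,S}\|_{L^2\to L^qL^r}\le\|K_0\|_{q,r}^{1/2}+\sum_M\|K_M\|_{q,r}^{1/2}.$$
By (5), the terms $\|K_0\|_{q,r}^{1/2}$ sum to $O(H^{2\kappa})$ over all $S\lesssim R\le H$. Only the $K_M$ remain.

### (B) $d\ge3$, $4<r<10$, $\kappa\ge\frac{4\delta-1}{18}$, $\nu\ge\frac23(4\delta-1)$

Considering $M\le\rho$ and $M\ge\rho$ separately, we see that $\rho^3w^2\lesssim\rho M=D/S$. So (11) gives
$$\|K_M\|_{q,r}\lesssim D^{-2\kappa}(D/S)^{(4\delta-1)/3}\sum_{\varepsilon\ge1/(2S)}\varepsilon^{1-3\delta}\lesssim D^{4\kappa}S^{-c}$$
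for some $c>0$. We used that $3\delta-1<(4\delta-1)/3$ when $r<10$. The square roots sum over $S$ and $M$ to $O(H^{2\kappa})$, uniformly in $R$. This suffices because $r<\infty$.

### (C) $d=3$, $(q,r)=(9/4,\infty)$

Here $\kappa=1/18$ and $\nu=8/9$. We must sum the square roots over $R$, $S$ and $M$ to $O(H^{1/9})$.

If $M\ge C\rho$, only $\varepsilon=1$ occurs. Put $\mu=M/\rho^2$, so that $\rho^3=D/(S\mu)$. Then (11) gives
$$\|K_M\|_{9/4,\infty}\lesssim D^{2/9}S^{-1/3}\min(\mu^{5/9},\mu^{-1/3}).$$
The dyadic numbers $(D,S,\mu)$ determine $(R,S,M)$. Hence the square roots sum to $O(H^{1/9})$.

If $M<C\rho$, then $w\lesssim1/\rho$, and (11) gives
$$\|K_M\|_{9/4,\infty}\lesssim M^{-1/9}S^{7/18}.$$
For a second bound, take $q_0$ with $\frac12-\frac1{q_0}=\frac1{200}$. By (12), $\|K_M\|_{\infty,\infty}\lesssim1$. Interpolating this with (5) at $(q_0,\infty)$ gives
$$\|K_M\|_{9/4,\infty}\lesssim H^{1/50}M^{8/9}.$$
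Since $SM^2\lesssim D\lesssim H$, the geometric mean of the two bounds is
$$H^{1/100}(SM^2)^{7/36}\lesssim H^{1/100+7/36}.$$
This exponent is less than $2/9$, and there are only $O(\log^3H)$ triples. This proves (C).

### (D) $d=2$, $(q,r)=(5,\infty)$

Here $\kappa=1/20$. We first show that, for $|I|\le cR$ with $c$ small,
$$\|U_{R,S}f\|_{L^2(I;L^\infty)}^2\lesssim S^{1/2}\|f\|_2^2 . \tag{14}$$
On intervals of length $O(S)$ this follows from Lemma 3 at $(4,\infty)$ and Hölder's inequality. That proves (14) when $S\sim R$. It also bounds, in $\|\cdot\|_{2,\infty}$, the part of $K$ cut off smoothly to $|T|\lesssim S$.

For $CS\le|T|\le cR$, every phase in the reflection sum (9) has $\alpha$-derivative of size $|T|+|N|R$. That derivative and the amplitude both obey symbol bounds at scale $S^2$. Two integrations by parts give
$$|K|\lesssim S\sum_N\big(S^2(|T|+|N|R)\big)^{-2}\lesssim T^{-2}.$$
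This is integrable over $|T|\ge1$, so (14) follows.

Summing over time intervals, (14) gives $\|K_M\|_{2,\infty}\lesssim MS^{1/2}$. From (5) and (12) we also have
$$\|K_M\|_{4,\infty}\lesssim M^{1/2},\qquad\|K_M\|_{\infty,\infty}\lesssim\big(R/(MS)\big)^{1/2}.$$
Interpolating in two ways,
$$\|K_M\|_{5,\infty}^5\lesssim\min\Big\{M^2\Big(\frac R{MS}\Big)^{1/2},\ M^2S\Big(\frac R{MS}\Big)^{3/2}\Big\}=DS^{-1/2}\min\Big(\frac MR,\frac RM\Big)^{1/2}.$$
The tenth roots sum over dyadic $D\lesssim H$, $S$ and $M/R$ to $O(H^{1/10})$. This is (4).

### The remaining pairs

For $d=2$, interpolate (D) with $(\infty,2)$ and apply (T3).

Let $d\ge3$. On the line $\kappa=\frac{4\delta-1}{18}=\frac29(\frac14-\frac1r)$, with $r>4$, we have
$$\nu\ge4\delta-1-2\kappa=\tfrac89(4\delta-1).$$
So (B) applies on this line when $r<10$.

- For $d=3$, interpolation with (C) gives the whole segment $4<r\le\infty$.
- For $d=4$, the segment ends at $(2,46/7)$, so (B) covers it.
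- For $d=5$, (B) gives $(2,r)$ for $r$ slightly larger than $4$.

In each case these pairs accumulate at the point $r=4$, $\kappa=0$. Interpolation with $(\infty,2)$ and (T3) give all remaining pairs in conditions 1 and 2. Condition 3 is (A). For $d\ge6$, (A) and (T3) give every admissible pair.

## 6. Necessity

**The condition $\kappa\ge0$.** Use only the mode $k=1$, with $\eta$ in a box of dimensions $H^{5/2}\times(H^{3/2})^{d-2}$ around $(\frac32\lambda,0,\dots,0)$. On this box $\tau$ is affine up to $O(1)$. For $T\le cH$ the solution therefore stays comparable to its maximum on a set of rescaled volume $H^\sigma$. Thus (4) forces $H^{1/q-\sigma\delta}\lesssim H^{2\kappa}$, that is, $\kappa\ge0$.

### The main example

Let $R$ be large and let $H=RQ$, where $Q=R$ or $Q=R^2$. For $d=2$ we use only $Q=R$, and we omit all transverse variables. Write
$$\eta=\lambda\theta\Big(\sqrt{1-|\zeta|^2/H^2},\ \zeta/H\Big),\qquad Y=\lambda(t+y_1),\qquad Z=H^2(y_2,\dots,y_{d-1}).$$
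The rescaled spatial measure is $dX\,dY\,dZ$. For $s\in\mathbb R$ and $v\in\mathbb R^{d-2}$ put
$$\alpha=R^2+s,\qquad\zeta=\Big(\frac s{2R}+\frac{v_1}Q,\ \frac{v_2}{\sqrt H},\dots,\frac{v_{d-2}}{\sqrt H}\Big).$$
The coupling of $\zeta_1$ to $s$ is the essential point.

Fix a nonzero smooth bump $b_2\ge0$ supported in $1<\theta<\frac32$ and $|s|,|v|<1$. Define
$$u=\sum_N\int e^{i(t\tau+y\cdot\eta)-iNL(\theta^{2/3}\alpha)}\,\mathrm{Ai}\big(\theta^{2/3}(X-\alpha)\big)\,b_2(\theta,s,v)\,d\theta\,ds\,dv .$$
We have $dv=V\,d\zeta$, where $V=H^\sigma/R$ for $d\ge3$ and $V=1$ for $d=2$. Applying (2) at fixed $(\theta,\zeta)$ shows that $u$ has the form (3), with spectrum in $[\lambda,2\lambda]$. For each $\theta$ only $O(R)$ modes occur, and $L'(\omega_k)\sim R$. Plancherel's theorem gives
$$\|u(0)\|_2^2\lesssim V .$$

Fix a small $c>0$ and let $0\le T\le cH$. Choose an integer $N\ge0$ such that $T_*:=Tg'(R^2)-2NR$ lies in $[-R,R]$. Then $N\lesssim R^2$. Put
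$$Y_*=Y+Tg(R^2)-\tfrac43NR^3 .$$

**Lemma 5.** *If $c$ is small, $C$ is large and $R$ is large, then $|u|\gtrsim a^{-1/2}$ whenever $X=R^2-a^2$ with $C\le a\le\sqrt R$, and*
$$\Big|T_*+\frac{Z_1}{2R}-a\Big|\le c,\quad\big|Y_*-\tfrac23a^3\big|\le c,\quad|Z_1|\le cQ,\quad|Z_j|\le c\sqrt H\ \ (j\ge2).$$

*Proof.* Here $|Y|\lesssim HR^2$ and $|\zeta|\lesssim1/R$. By Taylor expansion, the exponent in the $N$th term is $i$ times
$$\theta\Big[Y_*+s\Big(T_*+\frac{Z_1}{2R}\Big)+\frac{T|\zeta|^2}2-\frac{Ns^2}{2R}\Big]-\frac{N\pi}2+O\Big(c+\frac1R\Big).$$
For $d\ge3$ the quadratic terms cancel up to $O(c+1/R)$, because
$$\frac{T|\zeta|^2}2=\frac{Ts^2}{8R^2}+O(c),\qquad\frac N{2R}=\frac T{8R^2}+O\Big(\frac1R\Big).$$
For $d=2$ we have $Q=R$, so $Ns^2/(2R)$ is itself $O(c+1/R)$.

The two branches of the Airy factor have phases $\pm\theta\big(\frac23a^3+as+O(1/a)\big)$. With the minus sign, the total phase is constant up to $O(c+1/C)$. This branch contributes $\gtrsim a^{-1/2}$ in modulus.

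With the plus sign, the $\theta$-derivative of the phase has size $a^3$. This branch contributes $O(a^{-7/2})$.

For the term of index $N'\ne N$, the $\theta$-derivative has size $|N'-N|R^3$, since $a^3\le R^{3/2}$. The higher $\theta$-derivatives are $O(|N'|R^{-3})$. After two integrations by parts, these terms sum to $O(R^{-6})$. ∎

For given $T$ and $Z$, the set in Lemma 5 has $X$-length comparable to $a$ and $Y$-length comparable to $1$. We now draw three conclusions, with the usual interpretation when $r=\infty$.

**Dimension two.** The times with $T_*\in[2C,2C+1]$ have measure comparable to $R$, and $\|u(T)\|_r\gtrsim1$ at those times. So (4) forces $R^{1/q}\lesssim R^{4\kappa}$. This is $\kappa\ge\delta/10$, the condition of [8].

**Dimension $d\ge3$, with $Q=R^2$.** For a positive proportion of times we have $|T_*|\le cR/4$. At such a time, varying $Z_1$ lets $a$ take every value in $[2C,\sqrt R/2]$. Hence
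$$\|u(T)\|_r^r\gtrsim\frac VR\,\Lambda_r,\qquad\Lambda_r=\int_{2C}^{\sqrt R/2}a^{1-r/2}\,da .$$
Thus (4) forces $H^{1/q}V^{-\delta}R^{-1/r}\Lambda_r^{1/r}\lesssim H^{2\kappa}$. Since $H=R^3$, this reads
$$R^{2(1/4-1/r)}\Lambda_r^{1/r}\lesssim R^{9\kappa}.$$
For $r>4$ it gives $\kappa\ge\frac29(\frac14-\frac1r)$. For $r=4$ we have $\Lambda_4\sim\log R$, so $\kappa>0$ is necessary.

**Dimension three, with $Q=R$.** Suppose $\kappa=0$ and $r>2$. Then $q\delta=1$ and $V=R$. For $T_*\in[3C,\sqrt R/3]$, Lemma 5 gives
$$\|u(T)\|_r\gtrsim(RT_*)^{-\delta}\|u(0)\|_2 .$$
The number of available values of $N$ is comparable to $R$. Therefore
$$\frac{\|u\|_{L^qL^r}^q}{\|u(0)\|_2^q}\gtrsim R\int_{3C}^{\sqrt R/3}\frac{dT_*}{RT_*}\sim\log R,$$
which contradicts (4). This completes the proof of the Theorem. ∎
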